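# Rank rigidity for CAT(0) spaces with the duality condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a proper, geodesically complete CAT(0) space, and let $\Gamma$ be a group of isometries satisfying the Chen–Eberlein duality condition. We prove that either $\Gamma$ contains a rank one isometry, or $X$ is a product, a symmetric space of higher rank, or a Euclidean building of higher rank. This extends the Rank Rigidity Theorem from Hadamard manifolds to CAT(0) spaces. No assumption is made on dimension, cell structure, cocompactness or periodic flats.

## 1. Introduction

Throughout, $X$ is a proper, geodesically complete CAT(0) space with more than one point. A *line* is a complete unit speed geodesic $c$, and its ends are $c^\pm\in\partial X$. An isometry has *rank one* if it has an axis that bounds no flat half-plane.

A group $\Gamma\le\operatorname{Isom}(X)$ satisfies the *duality condition* [CE] if for every line $c$ there are $\gamma_n\in\Gamma$ with
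$$\gamma_nx\to c^+,\qquad \gamma_n^{-1}x\to c^-\qquad(x\in X).$$
Equivalently, the geodesic flow is nonwandering modulo $\Gamma$. This holds, for example, if $\Gamma$ is discrete and the geodesic flow of the quotient preserves a finite measure of full support.

A basic question is when an abundance of flats, or of round spheres at infinity, forces a building structure. Balser and Lytchak [BL] proved that an $n$-dimensional CAT(1) space in which any two points lie in a round $n$-sphere is a building, provided it has a nonempty relatively compact open subset. Nagano [Na] showed by a free construction that the proviso cannot be dropped. Tits boundaries are usually far from locally compact. Finding a well-behaved open set in them is a central difficulty in the Rank Rigidity Conjecture for CAT(0) spaces [BBu, S1].

### Previous results

For Hadamard manifolds, rank rigidity was proved by Ballmann [Ba1] and Burns–Spatzier [BS]. It holds under the duality condition alone; see Eberlein–Heber [EH] and [Ba2].

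For singular spaces it has been proved, for suitable group actions, in the following cases:

- 2-dimensional complexes and 3-dimensional Euclidean complexes (Ballmann–Brin [BB1, BB2]);
- cube complexes (Caprace–Sageev [CS]);
- spaces with a cocompact amenable group and no point at infinity fixed by all isometries (Caprace–Monod [CM]);
- spaces with a geometric action and no 3-flats (Stadler [S3], after Ricks [Ri]);
- spaces in which every geodesic lies in an $n$-flat and some $n$-flat is periodic, provided that $\dim\partial_TX=n-1$, or that there is a geometric action and the periodic flat bounds no flat half-space (Stadler [S1, S2]).

Under the duality condition alone, Ontaneda and Ricks [OR] proved that the parallel set of a generic line is a flat of a fixed dimension. This is our starting point.

### New results

**Theorem A.** *Suppose that $\Gamma\le\operatorname{Isom}(X)$ satisfies the duality condition. Then one of the following holds.*

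1. *$\Gamma$ contains a rank one isometry.*
2. *$X$ is a metric product of two unbounded spaces.*
3. *$X$ is an irreducible symmetric space or an irreducible Euclidean building, of rank at least two.*

In particular, under the duality condition a Tits boundary of diameter $\pi$ is a spherical join or a spherical building. So irreducible exotic spaces of Nagano's kind never occur at infinity.

**Corollary B.** *If $\Gamma\le\operatorname{Isom}(X)$ has unbounded orbits and acts minimally on $\partial X$, then $\Gamma$ contains a rank one isometry or $X$ is a Euclidean space.*

Combine this with the known converse [BBu]. For $X\neq\mathbb R$, a group acting geometrically on $X$ then contains a rank one isometry if and only if it acts minimally on $\partial X$.

We do not prove that every geometric action satisfies the duality condition; to our knowledge this is open. By Theorem A, it would imply the full Rank Rigidity Conjecture for geometric actions. The singular results listed above do not assume duality, so they are not formally contained in Theorem A.

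### Method

For a flat $F$ and a point $x$, we regard the Busemann function $b_v(x)$ as a convex function of the direction $v\in F$. For generic $F$, these functions are differentiable outside countably many hyperplanes, called walls, and a set of codimension two (§§3–4). A reflection argument shows that there are only finitely many walls (§5).

Off the walls, the boundary maps induced by suitable elements of $\Gamma$ cannot fold $\partial F$. Their Jacobians have constant sign and are bounded away from zero, so their limits are open maps. This produces Weyl chambers (§6), from which we assemble a product or a building (§§7–8).

Several ingredients come from earlier work. Pairs of ideal points subtending a constant angle are central in the Riemannian proofs [EH, Ba2]. Producing them from limits of boundary maps follows Guralnik–Swenson [GS]. Spaces of strong asymptote classes and their perspectivities come from Leeb [Le]. Finiteness of singular directions for periodic Morse flats is due to Stadler [S1].

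## 2. Preliminaries

The boundary $\partial X$ carries the cone topology. We write $\angle=\sup_x\angle_x$ for the angular metric and $b_\xi$ for a Busemann function of $\xi$. We use the following standard facts [Ba2, BH, KL].

**(P1)** For fixed $x$, the angle $\angle_x$ is continuous. The metric $\angle$ is lower semicontinuous. Normalized Busemann functions depend continuously on their centres. On the ray from $x$ to $\eta$, the convex function $b_\xi$ has initial slope $-\cos\angle_x(\xi,\eta)$ and limiting slope $-\cos\angle(\xi,\eta)$.

**(P2)** The parallel set of a flat $H$ splits as $P(H)=H\times Y$, and it is the intersection of the parallel sets of the lines in $H$. For a line $c$, the set $P(c)$ is the minimum set of $b_{c^+}+b_{c^-}$. The function $b_\xi$ is affine on $H$ if and only if $\xi\in\partial P(H)$.

**(P3)** Let $C$ be closed and convex in a complete CAT(0) space. Projection to $C$ does not increase $b_\xi$ for $\xi\in\partial C$. If $\partial C$ contains the ends of a line, then $C$ contains a parallel line.

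**(P4)** If $\xi_n\to c^+$, there are lines $c_n\to c$ with $c_n^+=\xi_n$. This uses geodesic completeness.

Fix $\xi\in\partial X$, and let $x_t$ be the point at distance $t$ from $x$ on the ray to $\xi$. Put
$$d_\xi(x,y)=\lim_{t\to\infty}d(x_t,y_t).$$
The associated complete metric space $\hat X_\xi$ is CAT(0); see [Le, §2.1]. Indeed, the four-point condition passes to the limit, and geodesic completeness provides approximate midpoints. The lines ending at $\xi$ become parallel, so $\hat X_\xi$ splits off a line with coordinate $-b_\xi$.

If $c^+=\xi$, then $P(c)$ embeds isometrically in $\hat X_\xi$. Hats denote images in $\hat X_\xi$, including images of ideal points of such parallel sets.

**From now on $\Gamma$ satisfies the duality condition.** Let $E$ be the closure of $\Gamma$ in $(\partial X)^{\partial X}$ under pointwise convergence. It is a compact semigroup, and its elements are 1-Lipschitz for $\angle$. A line $c$ is *recurrent* if $\gamma_nc(t_n+\cdot)\to c$ for some $\gamma_n\in\Gamma$ and $t_n\to\infty$. The next lemma is classical; cf. [Ba2, III.1].

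**Lemma 2.1.**

(a) *For $y\in X$ and $\xi,\eta\in\partial X$ there is $f\in E$ with $\angle(f\xi,f\eta)\le\angle_y(\xi,\eta)$.*

(b) *Every orbit closure in $\partial X$ is minimal.*

(c) *Recurrent lines form a residual set in the space of lines.*

*Proof.* Call $\xi,\xi'$ *dual* if $\gamma_nx\to\xi$ and $\gamma_n^{-1}x\to\xi'$ for some sequence in $\Gamma$. Let $f\in E$ be a cluster point of this sequence. The angle sum inequality gives
$$\angle_x(\gamma_ny,\gamma_n\eta)\le\pi-\angle_y(\gamma_n^{-1}x,\eta).$$
Hence
$$\angle(\xi,f\eta)\le\pi-\angle_y(\xi',\eta)\qquad(y\in X,\ \eta\in\partial X).\tag{1}$$

(a) Apply (1) to the ends $\xi,\xi'$ of a line through $y$. Then $f\xi=\xi$, and the right side is at most $\angle_y(\xi,\eta)$.

(b) The set $\eta^*$ of points dual to $\eta$ is closed and invariant, and $(\gamma\eta)^*=\eta^*$. If $\xi,\eta$ are the ends of a line, then duality and (1) give $\eta^*=\overline{\Gamma\xi}$.

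Suppose $\gamma_n\xi\to\zeta$. Choose lines through a fixed point with ends $\gamma_n\xi$ and $\eta_n$. They subconverge to a line with ends $\zeta$ and $\eta$. Since $\eta_n\in\xi^*$, we have $\eta\in\xi^*$. Thus $\xi\in\eta^*=\overline{\Gamma\zeta}$.

(c) Given $c$, choose $\gamma_n$ by duality. Let $c_n$ be a line passing through $c(-T)$ at time $-T$ and through $\gamma_nc(T)$ at a later time $t_n+T$. Both $c_n$ and $\gamma_n^{-1}c_n(t_n+\cdot)$ converge to $c$ on $[-T,T]$. So every line is nonwandering, and Baire's theorem gives the claim. ∎

Call $R\subset\partial X$ *rigid* if $\angle_x(\xi,\eta)=\angle(\xi,\eta)$ for all $\xi,\eta\in R$ and all $x\in X$. By (P1), a limit of rigid pairs is rigid, and the angles converge. Thus elements of $E$ map rigid sets isometrically onto rigid sets. By (P1) and (P2),
$$R\text{ rigid},\ c^+\in R\quad\Longrightarrow\quad R\subset\partial P(c).\tag{2}$$

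**Lemma 2.2.** *For every $\xi\in\partial X$ there is $e\in E$ such that $e\xi=\xi$ and $e(\partial X)$ is rigid.*

*Proof.* Let $I\subset E$ be a minimal nonempty closed set invariant under left multiplication by $\Gamma$. By Lemma 2.1(b), $I\xi=\overline{\Gamma\xi}$, so some $e\in I$ fixes $\xi$.

For every $f\in E$, minimality gives $g\in E$ with $gfe=e$. Hence $f$ is isometric on $e(\partial X)$. Lemma 2.1(a) now shows that this set is rigid. ∎

**Theorem 2.3** (Ontaneda–Ricks [OR]). *There is an integer $k\ge1$ such that $P(c)$ is a $k$-flat for a residual set of lines $c$.*

Call a line *generic* if it is recurrent and its parallel set is a $k$-flat. Call the forward end of a generic line *regular*. Generic lines are dense, so every line lies in a $k$-flat.

If $k=1$, some line bounds no flat half-plane. Duality then gives a rank one isometry in $\Gamma$ [Ba2, Lemmas III.3.1 and III.3.2]. **We therefore assume $k\ge2$.**

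**Lemma 2.4.** *If $\xi$ is regular, then for every line $c'$ ending at $\xi$, the set $P(c')$ is a $k$-flat that maps onto $\hat X_\xi$.*

*Proof.* Let $c$ be generic with $c^+=\xi$ and $\gamma_nc(t_n+\cdot)\to c$. The maps $x\mapsto\gamma_nx_{t_n}$ subconverge to a map $j:X\to P(c)$ with $d(jx,jy)=d_\xi(x,y)$.

On $P(c)$, the map $j$ is an isometric embedding fixing $c(0)$, so it is onto. Therefore $P(c)$ maps onto $\hat X_\xi$, and $\hat X_\xi\cong\mathbb R^k$. Finally, $P(c')$ contains a $k$-flat and embeds in $\hat X_\xi$. ∎

## 3. Busemann functions as functions of the direction

Let $F$ be a parametrized $k$-flat, identified with $\mathbb R^k$. We identify unit vectors with points of $\partial F$, and write $c_v$ for the line through $0$ in direction $v$.

For $x\in X$, the function $q\mapsto d(x,q)^2-|q|^2$ is convex on $F$. Half of its recession function is
$$B_x(v)=|v|\,b_{v/|v|}(x),$$
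where Busemann functions are normalized to vanish at $0$. Thus $B_x$ is convex and positively homogeneous. If $x\in F$, then $B_x(v)=-\langle x,v\rangle$.

Along a geodesic in $X$, the right derivative of $x\mapsto B_x(w)$ is $-|w|\cos\alpha_w$, where $\alpha_w$ is the angle to the ray in direction $w$. Since $|\alpha_w-\alpha_{w'}|\le\angle(w,w')$,
$$x\mapsto B_x(w)-B_x(w')\quad\text{is }|w-w'|\text{-Lipschitz}.\tag{3}$$
Along the ray $x_t$ towards a unit vector $v$, the same formula gives
$$-t|w|\le B_{x_t}(w)-B_x(w)\le-t\langle v,w\rangle.\tag{4}$$

Define the directional derivative
$$h_{v,u}(x)=\lim_{s\downarrow0}\frac{B_x(v+su)-B_x(v)}s.$$
By (3) it is $|u|$-Lipschitz in $x$. By (4),
$$h_{v,u}(x_t)=h_{v,u}(x)-t\langle v,u\rangle.\tag{5}$$

**Lemma 3.1.** *Let $u,v$ be orthonormal. Then $h_{v,u}(x)=b_{\hat u}(\hat x)$, where $b_{\hat u}$ is the normalized Busemann function on $\hat X_v$. In particular, $h_{v,u}=b_u$ on $P(c_v)$.*

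*Proof.* By (5), $h_{v,u}$ descends to a 1-Lipschitz function on $\hat X_v$. Its value at $ru$ is $-r$, so it is at most $b_{\hat u}$.

Conversely, the increments of a convex function are bounded above by its recession function. Together with (4), this gives, for $q\in F$,
$$d(x_t,tv+q)^2\le d(x_t,tv)^2+|q|^2+2t\langle v,q\rangle+2B_{x_t}(q)\le d(x,0)^2+|q|^2+2B_x(q).$$
Let $t\to\infty$. Then put $q=r(v+su)$, subtract $|q|^2$, divide by $2r$, and let $r\to\infty$. By the product structure of $\hat X_v$, the result is
$$B_x(v)+s\,b_{\hat u}(\hat x)\le B_x(v+su).$$
This gives the reverse inequality. ∎

Call $v\ne0$ *smooth* if every $B_x$ is differentiable at $v$. In that case
$$\rho_v(x)=-\nabla B_x(v)$$
defines a 1-Lipschitz retraction $X\to F$. For any $v\neq0$, put
$$L_v=\{u:\ h_{v,u}+h_{v,-u}\equiv0\},\qquad N=\{v\neq0:\ \operatorname{codim}L_v\ge2\}.$$
The set $L_v$ is a linear subspace containing $v$, and $v$ is smooth exactly when $L_v=F$. Lemma 3.1 and (P2) give
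$$P(c_v)=P(L_v).\tag{6}$$

If $P(F)=F$, a *wall* of $F$ is a linear hyperplane $H\subset F$ with $P(H)\ne F$.

**Lemma 3.2.** *Almost every vector is smooth, and $\mathcal H^{k-1}(N)=0$. If $P(F)=F$, then $F$ has at most countably many walls, and $L_v\subset H$ for every nonzero $v$ in a wall $H$.*

*Proof.* Choose a dense sequence $x_i$ in $X$ and weights $\lambda_i>0$ with $\sum\lambda_id(x_i,0)<\infty$. The subdifferential of the convex function $\sum\lambda_iB_{x_i}$ at $v$ has dimension $\operatorname{codim}L_v$.

For a convex function on $\mathbb R^k$, the set where the subdifferential has dimension at least $j$ has $\sigma$-finite $\mathcal H^{k-j}$-measure [AAC]. This proves the first statement.

Let $H$ be a wall with unit normal $\nu$, and let $x\in P(H)\setminus F$. Then $B_x$ is the sum of a linear function on $H$ and a function of the normal coordinate. By (P2), $B_x(\nu)+B_x(-\nu)>0$. Hence $L_v\subset H$ for $v\in H$. Finally, a set of $\sigma$-finite $\mathcal H^{k-1}$-measure contains at most countably many hyperplanes. ∎

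## 4. A family of flats

Let $\mathcal F_0$ be the set of parametrized $k$-flats with $P(F)=F$, and let $\mathcal F$ be its closure under locally uniform convergence. Every line lies in a flat of $\mathcal F$. By Lemma 2.4, a $k$-flat with a regular point at infinity belongs to $\mathcal F_0$.

Call $F\in\mathcal F$ *generic* if $c_v$ is generic for a dense set of unit vectors $v$.

**Lemma 4.1.** *Generic flats are dense in $\mathcal F$.*

*Proof.* Fix a unit vector $v$ and an open dense set $O$ of lines. By Baire's theorem it suffices to show that the open set $\{F\in\mathcal F:c_v\in O\}$ is dense.

Let $F\in\mathcal F_0$. After an arbitrarily small rotation of the parametrization, $v$ is smooth, so $P(c_v)=F$ by (6). Choose generic lines $c_n\in O$ converging to $c_v$. The flats $P(c_n)\in\mathcal F_0$ subconverge to a $k$-flat containing $c_v$, which must be $F$. They can be parametrized to converge to $F$, with $c_n$ as their line in direction $v$. ∎

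**Lemma 4.2.** *Let $F\in\mathcal F$, and let $v\in\partial F$ be smooth. Every line $c$ ending at $v$ lies in a flat of $\mathcal F$ on which $\rho_v$ is isometric.*

*Proof.* Suppose first that $v$ is regular. By Lemmas 2.4 and 3.1, $v$ is automatically smooth, and $\rho_v$ is the map $X\to\hat X_v=\hat F\cong F$. So $P(c)$ is the required flat.

In general, choose generic flats $F_n\to F$ and unit vectors $v_n\to v$ that are regular in $\partial F_n$. The convex functions $B_x^{F_n}$ converge to $B_x$, which is differentiable at $v$. Hence $\rho^{F_n}_{v_n}\to\rho_v$ pointwise, and so locally uniformly. Apply the first case to lines $c_n\to c$ given by (P4), and pass to a limit. ∎

For a line $c$, let $D(c)\subset\partial P(c)$ be the set of points $a$ with $\angle(a,c^+)=\pi/2$ that lie at infinity of a flat of $\mathcal F$ containing a line parallel to $c$. This set is unchanged if $c$ is reversed.

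**Lemma 4.3.** *Let $c,c'$ be lines with the same forward end $\xi$, and let $a\in D(c)$. There are a flat $F'\in\mathcal F$ containing $c'$ and a point $a'\in\partial F'\cap D(c')$ with $\hat a'=\hat a$ in $\partial\hat X_\xi$.*

*Proof.* Choose $F\in\mathcal F$ as in the definition of $D(c)$. In it, $\xi$ and $a$ are orthonormal vectors $v$ and $u$. Choose smooth vectors $v_n=v+s_nu+o(s_n)$ with $s_n\downarrow0$.

The maps $\rho_{v_n}$ subconverge to a 1-Lipschitz map $\rho:X\to F$. When a point is approached from direction $u$, the gradients of a convex function accumulate at subgradients maximizing $\langle\cdot,u\rangle$ [Ro, Theorem 24.6]. Thus
$$\langle\rho,v\rangle=-b_v,\qquad\langle\rho,u\rangle=-h_{v,u}.$$

By Lemma 4.2, (P4) and a passage to the limit, $\rho$ is isometric on some $F'\in\mathcal F$ containing $c'$. Let $a'\in\partial F'$ correspond to $u$. It is orthogonal to $c'$, and $h_{v,u}$ decreases at unit speed along the rays in $F'$ towards $a'$. By Lemma 3.1, $\hat a'=\hat a$. ∎

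**Lemma 4.4.** *For $F\in\mathcal F_0$ and $v\in\partial F$, the following are equivalent:*

(i) *$v$ is smooth;*

(ii) *$P(c_v)=F$;*

(iii) *$D(c_v)\subset\partial F$.*

*Moreover, every nonsmooth vector lies in $N$ or in a wall.*

*Proof.* By (6), (i) implies (ii), and clearly (ii) implies (iii).

Assume (iii). Take $x\in X$, a unit vector $u\perp v$, and a line $c'$ through $x$ ending at $v$. Lemma 4.3 gives $F'\supset c'$ and $a'\in\partial F'$ with $\hat a'=\hat u$.

Apply Lemma 4.3 in the other direction to the antipode of $a'$ in $\partial F'$. By (iii), its image lies in $\partial\hat F$, so it is the antipode of $\hat u$ there. Thus $\hat x$ lies on a line parallel to $\hat c_u$. By Lemma 3.1, $h_{v,u}(x)+h_{v,-u}(x)=0$. This proves (i).

Finally, if $v\notin N$ is not smooth, then $L_v$ is a hyperplane with $P(L_v)=P(c_v)\neq F$. ∎

## 5. A generic flat has finitely many walls

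Fix a generic flat $F$. For a wall $H$, write $P(H)=H\times Y$ and $F=H\times\ell$. Let $u_\pm$ be the ends of the line $\ell\subset Y$.

**Lemma 5.1.** *The boundary $\partial Y$ has at least three points. Each of $u_\pm$ is joined to every other point of $\partial Y$ by a line in $Y$.*

*Proof.* Choose a unit vector $v\in H\setminus N$. By Lemma 3.2, $L_v=H$. By (6) and Lemma 4.4, $\partial P(H)\ne\partial F$. This gives a third point.

Suppose that $z\in\partial Y$ satisfies $0<\theta=\angle(z,u_+)<\pi$. Choose $v$ with $\langle v,u_+\rangle>0$ and $c_v$ generic, and let $\gamma_nc_v(t_n+\cdot)\to c_v$. After passing to a subsequence, $\gamma_nz\to z'$, and the maps $q\mapsto\gamma_n(t_nv+q)$ converge to a parametrization of $P(c_v)=F$. By (P1),
$$b_z(t_nv+q)-b_z(t_nv)\longrightarrow-\cos\theta\,\langle q,u_+\rangle.$$
So $b_{z'}$ is affine on $F$, with gradient of norm less than one. But (P2) gives $z'\in\partial P(F)=\partial F$, so this norm equals one. This is a contradiction.

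Thus $u_+$ has infinite Tits distance from every other point of $\partial Y$, and the same holds for $u_-$. Points at Tits distance greater than $\pi$ are joined by a line [BH, II.9.21]. ∎

### Triangles of flats

Let $w\in\partial Y\setminus\{u_\pm\}$. Join $w$ to $u_\pm$ by lines $\ell_\pm$, and put $F_\pm=H\times\ell_\pm$. Any two of the three flats $F,F_+,F_-$ share a hemisphere at infinity. There are unique isometries
$$F\xrightarrow{\ \iota_1\ }F_+\xrightarrow{\ \iota_2\ }F_-\xrightarrow{\ \iota_3\ }F\tag{7}$$
that preserve the $H$-coordinate and the Busemann function of the common end in $Y$. Each fixes the common hemisphere pointwise. Their composition exchanges $u_+$ and $u_-$, so it is the reflection in an affine hyperplane parallel to $H$.

Both $F_\pm$ have regular points at infinity, so they belong to $\mathcal F_0$.

**Lemma 5.2.** *Let $\iota:F'\to F''$ be one of the maps (7), and let $c\subset F'$ be a line not parallel to $H$. For every $a\in D(c)$ there is $a'\in D(\iota c)$ such that $b_{a'}\circ\iota-b_a$ is constant on $F'$.*

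*Proof.* Orient $c$ so that $\xi=c^+$ lies in the interior of the common hemisphere. The product structure gives a constant $\delta\ge0$ with
$$d_\xi(p,\iota q)^2=d(p,q)^2+\delta^2\qquad(p,q\in F').\tag{8}$$
Thus $\hat F'$ and $\hat F''$ are parallel in $\hat X_\xi$, and $\iota$ induces the projection between them.

By Lemma 4.3, choose $a'\in D(\iota c)$ with $\hat a'=\hat a$. Let $\beta=b_{\hat a}$. Up to constants, $\beta$ restricts to $b_a$ on $P(c)$ and to $b_{a'}$ on $P(\iota c)$.

Let $C$ be the image of $P(\iota c)$ in $\hat X_\xi$. The distance to $C$ is convex and bounded on $\hat F'$, hence constant. So the projection of $\hat F'$ to $C$ is a flat parallel to $\hat F''$. Since $P(F'')=F''$, this flat is $\hat F''$, and the projection is $\iota$.

Now (P3) gives $\beta\circ\iota\le\beta$ on $\hat F'$. The reverse inequality follows by symmetry. ∎

Let $\mathcal B$ be the set of functions $b_w|_F+\text{const}$ with $w\in\partial X$. It is closed under locally uniform limits. Let $\mathcal W\subset\mathcal B$ consist of the non-affine functions that are invariant under translation by some linear hyperplane $H$.

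By (P2), such an $H$ is a wall, and $w\in\partial Y\setminus\{u_\pm\}$. By Lemma 5.1, every wall arises in this way.

View $\varphi\in\mathcal W$ as a function of the coordinate $s$ on $\ell$. For $\iota_1$ and $\iota_3$ we may take $\xi$ regular in (8), so $\delta=0$ by Lemma 2.4. The function $b_w$ is affine on $\ell_\pm$. Hence $\varphi$ has asymptotes $s+\alpha_+$ at $+\infty$ and $-s+\alpha_-$ at $-\infty$. The composition (7) sends $s$ to the solution $s'$ of
$$s+\alpha_+=-s'+\alpha_-.$$
So its mirror $M_\varphi$ lies where the two asymptotes cross. In particular, this reflection depends only on $\varphi$; call it $r_\varphi$. If $g$ is an isometry of $F$ and $\varphi\circ g^{-1}\in\mathcal W$, then the mirror of $\varphi\circ g^{-1}$ is $gM_\varphi$.

**Lemma 5.3.** *Let $\varphi,\psi\in\mathcal W$. Then $\psi\circ r_\varphi\in\mathcal W$ in each of the following cases:*

(a) *$M_\varphi$ and $M_\psi$ are not parallel;*

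(b) *some wall is neither parallel nor orthogonal to $M_\varphi$.*

*Proof.* (a) Write $\psi=b_a|_F+\text{const}$. Choose a line $c\subset F$ parallel to $M_\psi$ but not to $M_\varphi$. The triangle of flats belonging to $\psi$ shows that $a\in D(c)$.

Apply Lemma 5.2 three times, around the triangle belonging to $\varphi$. This gives $\psi\circ r_\varphi\in\mathcal B$, and hence $\psi\circ r_\varphi\in\mathcal W$.

(b) By (a), we may assume that $M_\psi$ is parallel to $M_0=M_\varphi$. Choose a mirror $M_1$ meeting $M_0$ at an angle $\theta\in(0,\pi/2)$. Let $M_j$ be the hyperplane through $M_0\cap M_1$ at angle $j\theta$, and let $r_j$ be the reflection in it.

By (a), $M_2=r_1M_0$ and $M_3=r_2M_1$ are mirrors of elements of $\mathcal W$. We have $r_0=r_2r_3r_1$. Apply $r_1,r_3,r_2$ to $\psi$ in turn. Just before these three steps, the mirror of the transported function has direction $0,2\theta,4\theta$, while the reflecting mirror has direction $\theta,3\theta,2\theta$. These are never parallel, so (a) applies at each step. ∎

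**Proposition 5.4.** *The flat $F$ has finitely many walls. They are exactly the reflecting hyperplanes of a finite reflection group $W\le O(k)$.*

*Proof.* By Lemma 5.3(a), the linear reflection in any wall permutes the walls. So it suffices to prove finiteness.

At most $k$ walls are orthogonal to all other walls. Discard them, and let $\mathcal W'\subset\mathcal W$ correspond to the remaining ones. By Lemma 5.3(b), the group generated by the $r_\varphi$ with $\varphi\in\mathcal W'$ preserves $\mathcal W'$. Let $G$ be its closure in $\operatorname{Isom}(F)$.

Since $\mathcal B$ is closed, $\varphi\circ g^{-1}\in\mathcal W$ for all $g\in G$ and $\varphi\in\mathcal W'$. There are only countably many walls. Hence the linear parts of the identity component of $G$ fix the unit normal $\nu_\varphi$ of every $M_\varphi$ with $\varphi\in\mathcal W'$. They also fix all vectors orthogonal to these normals.

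The identity component is therefore the group of translations by a subspace $T$. This subspace is invariant under the linear part of each $r_\varphi$. So each $\nu_\varphi$ lies in $T$ or in $T^\perp$.

*Normals in $T$.* Let $K\le O(k)$ be the closure of the group of linear parts of $G$. Write $\varphi=\varphi_0(\langle\cdot,\nu_\varphi\rangle)$, with $\nu_\varphi\in T$. Composing with translations in $T$ and taking limits, we find that
$$\varphi_0(\langle\cdot,A\nu_\varphi\rangle)\in\mathcal W\qquad\text{for all }A\in K.$$
So the compact orbit $K\nu_\varphi$ is countable, hence finite. Finitely many of these orbits span the same subspace as all of them, so $K$ acts on that subspace through a finite group. This group contains the reflection along each of these normals. Thus there are finitely many of them.

*Normals in $T^\perp$.* The group $G/T$ is a discrete subgroup of $O(T)\times\operatorname{Isom}(T^\perp)$. Since $O(T)$ is compact, its image in $\operatorname{Isom}(T^\perp)$ is a discrete group generated by reflections. The mirrors of such a group have finitely many directions [Bo, V, §3.6]. ∎

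## 6. Weyl chambers are rigid

We first record two observations about the functions $B_x$ of a $k$-flat $F$.

**Lemma 6.1.**

(a) *If $x$ lies in a $k$-flat $F'$, then $B_x$ is linear on the convex cone over $\partial F\cap\partial F'$.*

(b) *If all $B_x$ are linear on a closed convex cone with nonempty interior, then the unit vectors of this cone form a rigid set.*

*Proof.* (a) Parametrize $F'$ so that the common ideal points have the same coordinates in both flats. On the cone, $B_y^F-B_y^{F'}$ is independent of $y$. Taking $y\in F$ shows that it is concave, and taking $y\in F'$ shows that it is convex. So it is linear, and so is $B_x^{F'}$.

(b) For $v$ in the interior of the cone and $u$ in the cone, $B_x(u)=h_{v,u}(x)$. For unit vectors, (5) and (P1) give $\cos\angle_x(u,v)=\langle u,v\rangle$. This extends to the closed cone by continuity. ∎

We need two classical results of analysis [Re, Chapter II].

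- If uniformly Lipschitz maps from a ball in $\mathbb R^k$ to $\mathbb R^k$ converge uniformly, their Jacobian determinants converge weakly.
- A Lipschitz map from a ball in $\mathbb R^k$ to $\mathbb R^k$ with Jacobian determinant at least $1/2$ almost everywhere is open. This is a special case of Reshetnyak's theorem on mappings of bounded distortion.

Also, if $U$ is open and convex and $\mathcal H^{k-1}(N)=0$, then $U\setminus N$ is path connected. Indeed, almost every ray from a point outside $N$ misses $N$.

**Proposition 6.2.** *Let $F$ be generic, and let $\sigma\subset\partial F$ be a closed chamber of its reflection group. Then every $B_x$ is linear on the cone over $\sigma$, and $\sigma$ is rigid. Moreover, $\sigma=e(\partial X)$ for some $e\in E$.*

*Proof.* Let $v\in\sigma$ be smooth. Then $v$ lies in no wall, and $P(c_v)=F$. By Lemma 2.2, choose $e\in E$ with $ev=v$ and $R=e(\partial X)$ rigid. By (2), $R\subset\partial F$.

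*Step 1: $R$ is a neighbourhood of $v$ in $\partial F$.*

Choose $\gamma_n\in\Gamma$ converging to $e$ on a countable dense subset of $\partial F$. By lower semicontinuity of $\angle$, they converge to $e$ on all of $\partial F$. Let $\varepsilon_1,\dots,\varepsilon_k\in F$ be the standard basis. Define $\Phi_n:\mathbb R^k\to\mathbb R^k$ by
$$\Phi_n(w)_i=B_{\gamma_n^{-1}0}(w)-B_{\gamma_n^{-1}\varepsilon_i}(w).$$
By (3), these maps are uniformly Lipschitz. For unit $w$,
$$\Phi_n(w)_i=b_{\gamma_nw}(0)-b_{\gamma_nw}(\varepsilon_i)\longrightarrow\langle ew,\varepsilon_i\rangle.$$
So $\Phi_n$ converges to the homogeneous extension $\Phi$ of $e|_{\partial F}$. At a smooth vector $w$, the rows of $D\Phi_n(w)$ are
$$\rho_w(\gamma_n^{-1}\varepsilon_i)-\rho_w(\gamma_n^{-1}0).\tag{9}$$

We claim that there is a ball $U$ about $v$ such that $|\det D\Phi_n(w)|\ge1/2$ for all large $n$ and all smooth $w\in U$.

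If not, the inequality fails along sequences $n_j\to\infty$ and $w_j\to v$. By homogeneity we may take $|w_j|=1$. Since $\angle(\gamma_{n_j}w_j,\gamma_{n_j}v)\to0$ and $\gamma_nv\to v$, we have $\gamma_{n_j}w_j\to v$. By (P4), choose lines $c_j\to c_v$ ending at $\gamma_{n_j}w_j$.

By Lemma 4.2, $c_j$ lies in a $k$-flat $F_j$ on which the 1-Lipschitz map $\rho_{w_j}\circ\gamma_{n_j}^{-1}$ is isometric. Since $P(c_v)=F$, the flats $F_j$ converge to $F$ as subsets. Hence the Gram matrices of the rows (9) tend to the identity. This contradiction proves the claim.

By Proposition 5.4, we may shrink $U$ so that it meets no wall and does not contain $0$. By Lemma 4.4, its smooth vectors then form the connected set $U\setminus N$. The gradient of a convex function is continuous on the set where it exists. So for each large $n$, the determinant $\det D\Phi_n$ has constant sign on $U\setminus N$.

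Pass to a subsequence along which this sign is fixed. By weak convergence, either $\det D\Phi\ge1/2$ almost everywhere on $U$, or $\det D\Phi\le-1/2$ almost everywhere on $U$. Thus $\Phi|_U$ is open. Since $\Phi(v)=v$, Step 1 follows.

*Step 2: linearity.*

By Step 1, $R\cap\sigma$ contains a regular point $\xi$. Given $x\in X$, let $c$ be a line through $x$ ending at $\xi$. Then $P(c)$ is a $k$-flat, and it has $R$ at infinity by (2). By Lemma 6.1(a), $B_x$ is linear near $v$.

This holds for every smooth $v\in\sigma$. The smooth vectors form a connected dense subset of the cone over $\sigma$, and $\nabla B_x$ is locally constant on it. Hence $B_x$ is linear on the cone. By Lemma 6.1(b), $\sigma$ is rigid.

*Step 3: $R=\sigma$.*

By (2), the flats $P(c)$ of Step 2 have $R\cup\sigma$ at infinity. So all $B_x$ are linear on the convex cone spanned by $R\cup\sigma$. The interior of this cone therefore meets no wall, which forces $R\subset\sigma$. Finally, $e$ embeds the compact rigid set $\sigma$ isometrically in itself, so $e(\sigma)=\sigma$. ∎

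It follows that the chambers of any two generic flats embed isometrically in each other, and so they are isometric. Thus the group $W$ is independent of the generic flat, up to conjugacy. Fix $W$ and a chamber $\Delta\subset S^{k-1}$.

By Lemma 4.1, every $F\in\mathcal F$ can be parametrized so that the sets $w\Delta$, $w\in W$, are rigid and all $B_x$ are linear on the cones over them. We call these subsets of $\partial X$ *chambers*.

Suppose that $W$ fixes a unit vector $u$. Then $\{u,-u\}$ is rigid, so $X=P(c_u)=\mathbb R\times Y$. The factor $Y$ is unbounded because $k\ge2$, and case 2 of Theorem A holds. **In §§7–8 we assume that $W$ fixes no unit vector.** Then $\Delta$ is a simplex. The codimension one faces of chambers are called *panels*.

## 7. Types, and the reducible case

An *apartment* is a $k$-flat with a parametrization that sends every $w\Delta$ onto a chamber. All flats of $\mathcal F$ are apartments.

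Fix a chamber $\sigma_0$ of a generic flat $F_0$, and identify it with $\Delta$. Fix $\tau\in E$ with $\tau(\partial X)=\sigma_0$. Then $\tau$ maps each chamber isometrically onto $\Delta$.

Parametrize an apartment so that $\tau$ is the identity on its chamber $\Delta$. On an adjacent chamber, $\tau$ is an isometry onto $\Delta$ fixing the common panel, so it is the corresponding reflection. Continuing across panels, we see that $\tau$ is the folding map $S^{k-1}\to S^{k-1}/W=\Delta$. Call such a parametrization a *chart*. There are two consequences.

**(C1)** A chamber contained in the boundary of an apartment is one of the sets $w\Delta$. Indeed, $\tau$ is injective on it, so its interior meets no reflecting hyperplane.

**(C2)** The transition map between two charts at infinity is the restriction of an element of $W$. Indeed, it is the restriction of an orthogonal map $A$. The convex cone over its domain is covered by the finitely many subspaces $\ker(A-w)$, $w\in W$, so it lies in one of them.

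**Lemma 7.1.** *For every chamber $\sigma$ and every $x\in X$, some flat of $\mathcal F$ contains $x$ and has $\sigma$ at infinity.*

*Proof.* Let $\sigma$ be a chamber of $F\in\mathcal F$, and let $v$ be an interior point of $\sigma$. Then $v$ is smooth, and $b_u=-\langle\rho_v,u\rangle$ for $u\in\sigma$. Lemma 4.2 gives a flat $F'\in\mathcal F$ through $x$ on which $\rho_v$ is isometric. Each such $b_u$ decreases at unit speed along a ray of $F'$, so $u\in\partial F'$. ∎

The next proof adapts a connectedness argument from the Riemannian theory [Ba2, Chapter IV].

**Lemma 7.2.** *For any two chambers $\sigma_1,\sigma_2$, there is a chamber of a generic flat that shares an apartment with each of them.*

*Proof.* Choose $\gamma_n\in\Gamma$ converging to $\tau$ on $\sigma_1\cup\sigma_2$. Fix $i\in\{1,2\}$. It suffices to show that, for all large $n$, the chamber $\gamma_n\sigma_i$ shares an apartment with the chamber $-\sigma_0$ of $F_0$.

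Choose $v$ in the interior of $\sigma_0$ with $c_{-v}$ generic. For $t\ge0$, let $V_n(t)$ be the union of the rays from $-tv\in F_0$ to $\gamma_n\sigma_i$. By Lemma 7.1, it is a convex cone in a flat of $\mathcal F$. The function
$$\delta_n(t)=d(0,V_n(t))$$
is 1-Lipschitz and vanishes at $t=0$. For fixed $t$, it tends to zero as $n\to\infty$.

We claim that $\delta_n<1$ everywhere when $n$ is large. Otherwise $\delta_n(t_n)=1$ along a subsequence, with $t_n\to\infty$. The cones $V_n(t_n)$ then subconverge to a closed convex subset $V$ of a $k$-flat, with $d(0,V)=1$ and $\sigma_0\cup\{-v\}\subset\partial V$.

That flat lies in $P(c_v)=F_0$. The recession cone of $V$ contains $-v$ and a neighbourhood of $v$, so $V=F_0$. This contradicts $d(0,V)=1$.

Now fix a large $n$ and let $t\to\infty$. The flats containing $V_n(t)$ subconverge to a flat of $\mathcal F$ with $\gamma_n\sigma_i$ and $-v$ at infinity. Since $-v$ is regular, Lemma 2.4 and (2) show that this flat also has $-\sigma_0$ at infinity. ∎

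In particular, any two chambers are joined by a *gallery*, that is, a finite sequence of chambers in which consecutive ones share a panel.

**Lemma 7.3.** *For all $x\in X$ and $\xi,\eta\in\partial X$, we have $\angle_x(\xi,\eta)\ge\angle(\tau\xi,\tau\eta)$.*

*Proof.* Let $f\in E$. The map $\tau f$ also sends each chamber isometrically onto $\Delta$. So on each apartment it equals $g\tau$ for some isometry $g$ of $\Delta$. By Lemma 7.2, $g$ does not depend on the apartment. Hence
$$\angle(\tau\xi,\tau\eta)=\angle(\tau f\xi,\tau f\eta)\le\angle(f\xi,f\eta).$$
Now apply Lemma 2.1(a). ∎

**Proposition 7.4.** *If $W$ is reducible, then $X$ is a product of two unbounded spaces.*

*Proof.* Let $\mathbb R^k=V_1\oplus V_2$ be a nontrivial invariant orthogonal splitting, and put $A_i=\tau^{-1}(\Delta\cap V_i)$. In each chart, $A_i$ is the unit sphere of $V_i$. Thus a line with one end in $A_1$ has both ends in $A_1$.

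Let $\eta\in A_2$. By Lemma 7.3, $b_\eta$ has nonnegative slope in both directions at every point of such a line. So it is constant on the line.

Consider the closed convex sets
$$X_1(x)=\{y:\ b_\eta(y)\le b_\eta(x)\text{ for all }\eta\in A_2\}.$$
The set $X_1(x)$ contains every line through $x$ with ends in $A_1$. It is the union of these lines: in an apartment containing $x$ and $y$, the inequalities force $y-x\in V_1$.

Consequently $X_1(y)=X_1(x)$ for $y\in X_1(x)$. So these sets partition $X$, they are geodesically complete, and they all have boundary $A_1$. The distance to one of them is convex and bounded on each line of another, hence constant. Thus they are mutually parallel.

The parallel set of a geodesically complete closed convex set splits off that set as a factor [KL, §2.3.3]. Hence $X=X_1\times X_2$. Both factors are unbounded, since $A_1$ and $A_2$ are nonempty. ∎

## 8. The irreducible case

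Assume that $W$ is irreducible. We show that any two chambers share an apartment.

The *walls* of an apartment are now the reflecting hyperplanes of $W$ in a chart. For generic flats this agrees with the earlier definition. Its *roots* are the hemispheres at infinity bounded by walls.

Let $H$ be a wall of an apartment, and write $P(H)=H\times Y$. For $w\in\partial Y$, let $\alpha_w$ be the hemisphere spanned by $\partial H$ and $w$. Let $D_H$ be the set of $w$ for which $\alpha_w$ is a root of some apartment.

**Lemma 8.1.** *Let $\kappa\subset\partial H$ be a panel. Assigning to $w$ the chamber of $\alpha_w$ that contains $\kappa$ gives a bijection from $D_H$ to the set of chambers containing $\kappa$.*

*Two distinct such chambers share an apartment if and only if the corresponding points of $D_H$ are joined by a line $\ell'\subset Y$. In that case $H\times\ell'$ is an apartment.*

*Proof.* The map is injective because the hemispheres have disjoint interiors.

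Let $\sigma\supset\kappa$ be a chamber, and let $\eta$ be a relative interior point of $\kappa$. By Lemma 7.1, there is a flat of $\mathcal F$ through $-t\eta\in H$ with $\sigma$ at infinity. It contains the cone over $\kappa$ with tip $-t\eta$. As $t\to\infty$, these cones exhaust $H$. A limit flat therefore contains $H$ and has $\sigma$ at infinity. This proves surjectivity.

Suppose that $\ell'$ joins $w,w'\in D_H$. By (C2), charts for $\alpha_w$ and $\alpha_{w'}$ can be chosen to agree on $\partial H$. After composing one with the reflection in $H$ if necessary, they fit together to show that $H\times\ell'$ is an apartment.

Conversely, suppose the two chambers share an apartment. Take a line in it orthogonal to the wall through $\kappa$. Up to a constant, the derivative $h_{\eta,u}$ depends only on the germ of the arc at infinity leaving $\eta$ in direction $u$. So by Lemma 3.1, the image of this line in $\hat X_\eta$ has ends $\hat w$ and $\hat w'$. By (P3), the image of $P(H)$ contains a parallel line. Hence $w$ and $w'$ are joined in $Y$. ∎

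A *flag* is a pair $(\sigma,\kappa)$ of a chamber and one of its panels. Call it *good* if $\kappa$ lies in at least three chambers and $\sigma$ shares an apartment with each of them.

A *boundary flag* of a root $\alpha$ is a flag with $\sigma\subset\alpha$ and $\kappa\subset\partial\alpha$. By Lemma 8.1, if one boundary flag of $\alpha$ is good, then all are. We then call $\alpha$ good. All roots of a generic flat are good, by Lemma 5.1 and the fact that the flats $F_\pm$ of §5 belong to $\mathcal F$.

**Lemma 8.2.** *Suppose both roots of an apartment $F$ at a wall $H$ are good. Then the reflection in $H$ maps good roots at other walls to good roots.*

*Proof.* Choose a third point of $D_H$. By Lemma 8.1, we obtain a triangle of apartments and isometries as in (7). Each isometry fixes a root at $H$ pointwise, so it maps chambers to chambers.

A root at a different wall has a boundary flag in each of the two roots at $H$. So each of the three isometries fixes one of its boundary flags, and therefore preserves its goodness. At infinity, their composition is the reflection in $H$. ∎

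**Lemma 8.3.** *Every flag is good.*

*Proof.* First let $H$ be a wall of a generic flat $F$, and let $w\in D_H\setminus\{u_\pm\}$. Consider the apartment $F_+$, whose roots at $H$ are $\alpha_{u_+}$ and $\alpha_w$. Every root of $F_+$ at another wall has a boundary flag in $\alpha_{u_+}\subset\partial F$, so it is good.

Since $W$ is irreducible and $k\ge2$, some wall $H'$ of $F_+$ is neither parallel nor orthogonal to $H$. The reflection of $\alpha_w$ in $H'$ is a root at a third wall, so it is good. By Lemma 8.2 applied to $H'$, the root $\alpha_w$ is good. Thus every flag whose panel belongs to a generic flat is good.

Now let $\sigma$ be any chamber. By Lemma 7.2, it shares an apartment $F$ with a chamber $\bar\sigma$ of a generic flat. Consider the set of walls of $F$ at which both roots are good. It contains the walls bounding $\bar\sigma$. By Lemma 8.2, it is invariant under the reflections in these walls, which generate $W$. So it contains every wall of $F$, and all flags of $\sigma$ are good. ∎

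### Proof of Theorem A

Only the irreducible case remains. Suppose that chambers $\sigma,\sigma'$ share an apartment $F$, and that $\sigma''$ is adjacent to $\sigma'$ along a panel in a wall $H$ of $F$. Let $\alpha_u$ be the root of $F$ at $H$ containing $\sigma$. Let $w\in D_H$ correspond to $\sigma''$.

If $w=u$, then $\sigma''\subset\partial F$. Otherwise, Lemmas 8.1 and 8.3 give an apartment with boundary $\alpha_u\cup\alpha_w$. In both cases $\sigma$ and $\sigma''$ share an apartment. By induction along galleries, any two chambers share an apartment.

Chambers cover $\partial X$, because every line lies in a flat of $\mathcal F$. Hence any two points of the CAT(1) space $\partial_TX$ lie in the boundary of an apartment. By (C2), the charts are $W$-compatible. These are the axioms for a spherical building [KL, §3.2].

This building is thick by Lemma 8.3. It is irreducible, and it is connected because its dimension is $k-1\ge1$.

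Leeb's theorem [Le, Main Theorem] states that a proper, geodesically complete CAT(0) space whose Tits boundary is a connected thick irreducible spherical building is a symmetric space or a Euclidean building. So case 3 holds. ∎

### Proof of Corollary B

The limit set of $\Gamma$ is nonempty, closed and invariant, so it is all of $\partial X$. Thus for every $\xi$, the closed invariant set $\xi^*$ of points dual to $\xi$ is nonempty. By minimality it equals $\partial X$, so the duality condition holds.

If $k=1$, then $\Gamma$ contains a rank one isometry.

If $k\ge2$, take $F$, $\sigma$ and $e$ as in Proposition 6.2. For every $f\in E$, the map $ef$ restricts to an isometry of $\sigma$. By minimality, $E\xi=\partial X$ for every $\xi$, so these isometries act transitively on $\sigma$. A spherical chamber with nonempty boundary is not homogeneous. Therefore $\sigma=\partial F$.

Since $\partial F$ is rigid, $P(c_u)=X$ for every $u\in\partial F$. By (P2), $X=P(F)=F$. ∎
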